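\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\dist}{dist}

\title[Smooth Sums of Squares on the Line]{Every Nonnegative Smooth Function on the Line\\ Is a Sum of Two Smooth Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{26E10 (primary), 11E25, 47A68, 46L87 (secondary)}

\begin{document}

\begin{abstract}
A factor of a smooth positive semidefinite matrix function $F$ is a smooth matrix function $H$ of the same size with $H^*H=F$. We prove that in one variable a factor always exists. In particular, every nonnegative $C^\infty$-function on $\R$ is a sum of two squares of $C^\infty$-functions. This settles the denominator-free form of Hilbert's seventeenth problem for smooth functions in the only dimension in which it was open, and shows that the one-variable counterexamples reported in the literature cannot exist. The method is to localize at a scalar function, to glue local factors by unitary transition functions, and to remove the denominator with uniform estimates. The result extends to sections of bundles of finite-dimensional C*-algebras over one-dimensional manifolds.
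\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The positive elements of a C*-algebra are exactly the hermitian squares $h^*h$. Hilbert's seventeenth problem belongs to a long line of questions about how much of this statement survives in smaller algebras of functions. For polynomials in one variable all of it survives: a nonnegative real polynomial is a sum of two squares, and a positive semidefinite matrix polynomial has the form $H^*H$ (cf.\ \cite{Ja70}, \cite{RR71}). For polynomials in two variables even finite sums of squares do not suffice (cf.\ \cite{Mo67}). Smooth functions lie between polynomials and continuous functions, and for them the question can be phrased as follows.

\begin{definition}
(Factors). Let $I\subseteq\R$ be an interval and $F\in C^\infty(I,\M_N(\C))$. We write $F\geq0$ if all values of $F$ are positive semidefinite. A \emph{factor} of $F$ on $I$ is a function $H\in C^\infty(I,\M_N(\C))$ with $H^*H=F$.
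\end{definition}

\noindent
Does every $F\geq0$ on $\R$ have a factor? For $N=1$ this asks whether a nonnegative smooth function is a sum of two smooth squares. The difficulty lies at the points where $F$ vanishes to infinite order, and Glaeser \cite{Gl63} observed that one real square is not enough:

\begin{example}
The smooth function $f(x)=e^{-2/x^2}\bigl(\sin^2(1/x)+e^{-2/x^2}\bigr)$ is not the square of a $C^2$-function, because $(\sqrt f\,)''$ is unbounded along the points $1/(\pi n)$. It does have the factor $e^{-1/x^2}\bigl(\sin(1/x)+ie^{-1/x^2}\bigr)$.
\end{example}

Sums of squares of finite regularity have been studied closely since Fefferman and Phong \cite{FP78} used them to prove their inequality for pseudodifferential operators. In one variable the best result is due to Bony \cite{Bo05}: a nonnegative $C^{2k}$-function is a sum of two squares of $C^k$-functions. For a smooth function this gives one decomposition for each $k$, but the decompositions depend on $k$. In two or more variables there are nonnegative smooth functions which are not finite sums of smooth squares (cf.\ \cite{BBCP06}, \cite{KS21a} and Example \ref{plane}).

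It has long been reported that such functions also exist in one variable. Counterexamples attributed to P.~Cohen and D.~Epstein are mentioned in the literature (cf.\ \cite{Br79}, \cite{BCR98}, \cite{BBCP06}). No construction seems to have been published, and their existence is recorded as an open question in \cite{KS21a} (see also \cite{Pi07}). We show that there are none.

\begin{theoA}
Every smooth function $F\geq0$ on $\R$ with values in $\M_N(\C)$ has a factor. In particular, every nonnegative $f\in C^\infty(\R,\R)$ can be written as $f=g_1^2+g_2^2$ with $g_1,g_2\in C^\infty(\R,\R)$.
\end{theoA}

\noindent
To our knowledge the matrix case is new even if one only asks for a $C^k$-factor for each $k$. The positive square root of $F$ is locally Lipschitz \cite{Fr68}, and decompositions of class $C^{2,\delta}$ are obtained in \cite{KS21b} under additional hypotheses on $F$.

Our approach resembles the idea by which Wagner \cite{Wa13} defines noncommutative principal torus bundles: localize smoothly at a central element until a suitable element becomes invertible and the object becomes trivial, and then view the object as glued from these trivial pieces. For $N=1$ the connection is direct.

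\begin{remark}
(Relation to principal circle bundles). The circle acts on the set $P=\{(x,z)\in\R\times\C:\,|z|^2=f(x)\}$, and a factor of $f$ is a smooth section of $P\to\R$. After localization at the invariant function $f$, the coordinate $z$ is an invertible element of the first isotypic component. The localized system is therefore a trivial principal $\mathbb{T}$-bundle in the sense of \cite{Wa13}, and two factors differ there by a $\mathbb{T}$-valued function. What has to be added is control of the derivatives near the zeros of $f$.
\end{remark}

In Section \ref{sec:glue} we localize at a diagonal entry of $F$. This splits off one row of a factor and allows us to glue two factors without loss of derivatives.

Section \ref{sec:descent} leads back from the localized algebra to the original one. It is a smooth and quantitative version of the classical procedure that removes a denominator from a sum of squares one root at a time (cf.\ \cite{Ca64} for scalar polynomials).

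In Section \ref{sec:local} we construct factors, with uniform bounds, of functions that are close to a nonzero polynomial. The approximate complex zeros used there are modelled on Nirenberg's proof of the Malgrange preparation theorem \cite{Ni71}.

Section \ref{sec:global} contains the construction on the whole line. We tile the set of non-flat points by intervals on which $F$ is nearly polynomial. Decompositions of this kind, with a fixed degree, go back to \cite{FP78} and \cite{Bo05}. Here the degree tends to infinity as the intervals shrink, at a speed that depends on $F$. This is what produces a single smooth factor.

In Section \ref{sec:bundles} we pass to manifolds and obtain the following statement, which contains Theorem A.

\begin{theoB}
Let $\mathbb{A}\to M$ be a smooth bundle of nonzero finite-dimensional C*-algebras. If $\dim M\leq1$, then every positive smooth section has the form $h^*h$ with a smooth section $h$. If $\dim M\geq2$, then some positive smooth section is not a finite sum of such squares.
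\end{theoB}

The last section lists two open problems, and the Appendix collects three elementary facts from calculus.

\section*{Preliminaries and Notations}

Manifolds are smooth, second countable and without boundary. Intervals have positive length. For a compact interval $J$ we write $|J|$ for its length and $\lambda J$ for the interval with the same centre and length $\lambda|J|$. Matrices carry the operator norm, so a factor $H$ of $F$ satisfies $\|H(x)\|=\|F(x)\|^{1/2}$. We put
\[
\|H\|_{k,I}:=\max_{j\leq k}\,\sup_I\|H^{(j)}\|,\qquad |H|_{k,I}:=\max_{j\leq k}\,|I|^j\sup_I\|H^{(j)}\|.
\]
The second norm is used for compact $I$ and is invariant under affine changes of the variable. A function is \emph{flat} at a point if its Taylor series there is zero.

We shall prove the following assertion by induction on $N$. It is void for $N=0$.

\begin{itemize}
\item[$(\mathrm{F}_N)$] For each $k\geq1$ there are $m\geq k$ and $C>0$ such that every compactly supported $F\in C^\infty(\R,\M_N(\C))$ with $F\geq0$ has a factor $H$ on $\R$ with $\|H\|_{k,\R}\leq C\|F\|_{m,\R}^{1/2}$.
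\end{itemize}

\noindent
Note that $H$ is required to be smooth, although only $k$ of its derivatives are estimated.

\section{Smooth Localization and the Gluing of Factors}\label{sec:glue}

The aim of this section is to pass from one factor of $F$ to another inside a given interval. For a real smooth function $a$ on a manifold $M$ let $M_a:=\{a\neq0\}$. By \cite[Corollary 5.6]{Wa13}, the smooth localization of $C^\infty(M,\M_N(\C))$ at $a$ is the algebra $C^\infty(M_a,\M_N(\C))$. We work directly with the latter, so the proofs do not depend on this identification. Unlike the ring of fractions, this algebra contains $a^{-1/2}$ when $a\geq0$.

\begin{lemma}\label{split}
\emph{(Splitting after localization).} Let $F\geq0$ on $I$, and write
\[
F=\begin{pmatrix}a&b\\ b^*&D\end{pmatrix},\qquad S:=aD-b^*b,
\]
where $a$ is scalar and $b$ is a row. Then the following assertions hold:
\begin{itemize}
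\item[(a)] We have $S\geq0$. If $G$ is a factor of $S$, then $\begin{pmatrix}a&b\\0&G\end{pmatrix}$ is a factor of $aF$.
\item[(b)] If $H$ is a factor of $F$ on a subinterval of $I_a$ whose first column is a positive multiple of $e_1$, then
\[
H=\begin{pmatrix}\sqrt a&b/\sqrt a\\0&G\end{pmatrix}\quad\text{with}\quad G^*G=S/a.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Where $a>0$, the matrix $S/a$ is a Schur complement of $F$ and hence positive semidefinite. Where $a=0$, positivity forces $b=0$, so $S=0$. The other assertions follow by multiplying out the block matrices.
\end{proof}

\begin{proposition}\label{glue}
\emph{(Gluing of factors).} For all $N\geq0$ and $k\geq1$ there is a constant $\gamma(N,k)$ with the following property. If $H_0$ and $H_1$ are factors of the same function $F$ on a compact interval $I$, then $F$ has a factor $H$ on $I$ which agrees with $H_0$ near the left endpoint, agrees with $H_1$ near the right endpoint, and satisfies
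\[
|H|_{k,I}\leq\gamma(N,k)\max_{i=0,1}|H_i|_{k,I}.
\]
\end{proposition}

\begin{proof}
We use induction on $N$, the case $N=0$ being void. We may assume that $I=[-1,1]$ and $\|H_i\|_{k,I}\leq1$, and we have to bound $\|H\|_{k,I}$. In this proof ``bounded'' means bounded in terms of $N$ and $k$. If $F$ vanishes on $[-\frac12,\frac12]$, then so do both factors, and we take $H_0$ on $[-1,0]$ and $H_1$ on $[0,1]$. Otherwise we fix $x_0\in[-\frac12,\frac12]$ with $F(x_0)\neq0$ and proceed in three steps.

(i) We first choose a scale. Put $\mu(r):=\sup_{|x-x_0|\leq r}\|F(x)\|^{1/2}$. If $\mu(\frac12)\geq2^{-k}$, let $r:=\frac12$. If not, then $\mu(0)>0$ and continuity give $r\in(0,\frac12)$ with $\mu(r)=r^k$. In both cases $r^k\leq\mu(r)\leq2^kr^k$. The functions
\[
K_i(t):=r^{-k}H_i(x_0+rt),\qquad t\in[-1,1],
\]
are factors of one function $\widetilde F$. They satisfy $1\leq\sup\|K_i\|\leq2^k$ and $\|K_i^{(k)}\|\leq1$, so they are bounded in $C^k$ by Lemma \ref{interpolation}. It suffices to glue $K_0$ and $K_1$ to a factor $K$ that is bounded in $C^k$. Indeed, we then put $H(x_0+rt):=r^kK(t)$ and extend by $H_0$ on the left and $H_1$ on the right.

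(ii) Next, we bring both factors into triangular form. After multiplying $K_0$ and $K_1$ on the right by the same constant unitary matrix, we may assume that $a:=\widetilde F_{11}$ satisfies $a(t_0)\geq1$ for some $t_0$. On $\{a>0\}$ the vectors $\xi_i:=K_ie_1/\sqrt a$ have length one.

The map $Z\mapsto\exp(-Z)e_1$ from the skew-hermitian matrices to the unit sphere of $\C^N$ is a submersion at $0$. Hence there are $\delta=\delta(N)>0$ and a smooth skew-hermitian function $Z(\eta)$, defined for unit vectors $\eta$ with $|\eta-e_1|<2\delta$, such that $\exp(Z(\eta))\eta=e_1$. Since the $K_i$ are bounded in $C^1$, there is an interval $I'\subseteq[-1,1]$ containing $t_0$, of a length depending only on $N$ and $k$, on which $a\geq\frac14$ and $|\xi_i-\xi_i(t_0)|\leq\delta$.

Choose constant skew-hermitian matrices $Z_i$ with $\|Z_i\|\leq\pi$ and $\exp(Z_i)\xi_i(t_0)=e_1$. Choose a real cut-off function $\chi$, bounded in $C^k$ and supported in the interior of $I'$, which equals $1$ on the middle third $I''$ of $I'$. Put
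\[
U_i:=\exp\bigl(\chi\,Z(\exp(Z_i)\xi_i)\bigr)\exp(\chi Z_i)\quad\text{on }I',\qquad U_i:=1\quad\text{off }I'.
\]
These functions are smooth, unitary and bounded in $C^k$, and $U_i\xi_i=e_1$ on $I''$.

(iii) By Lemma \ref{split} (b), the factors $U_0K_0$ and $U_1K_1$ have the same first row and the same first column on $I''$, and their lower right blocks $G_0$ and $G_1$ are factors of the same function. The induction hypothesis glues $G_0$ and $G_1$ on $I''$ to a factor $G$ that is bounded in $C^k$. We define $K$ to be $U_0K_0$ to the left of $I''$, to be $U_1K_1$ to the right of $I''$, and to be the triangular matrix with lower right block $G$ on $I''$. This factor has the required properties.
\end{proof}

\section{Removing a Denominator}\label{sec:descent}

Lemma \ref{split} (a) produces a factor of $aF$, and hence a factor of $F$ in the localization at $a$. In this section we show how to cancel a quadratic divisor of $a$. The essential point is that the estimate stays uniform when the roots of the divisor approach the real axis.

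\begin{proposition}\label{descent}
\emph{(Cancellation of a quadratic divisor).} Let $k\geq1$, $p:=2k+2$ and $B\geq1$. Let $I\subseteq[-3,3]$ be a compact interval and $z=s+it$ with $s\in I$ and $|t|\leq1$. Suppose that $E\in C^\infty(I,\M_N(\C))$, that $K$ is a factor of $|x-z|^2E$ on $I$, and that $\|K\|_{p,I}\leq B$ and $\|E\|_{p,I}\leq B$. Then $E$ has a factor $L$ on $I$ with $\|L\|_{k,I}\leq C$, where $C$ depends only on $N$, $k$ and $B$.
\end{proposition}

\begin{proof}
If $t=0$, then $K(s)=0$, and $L(x):=K(x)/(x-s)=\int_0^1K'(s+\tau(x-s))\,d\tau$ is a suitable factor. Let $t\neq0$. All constants below depend only on $N$, $k$ and $B$.

(i) Let $T$ and $T_E$ be the Taylor polynomials of degree less than $p$ of $K$ and $E$ at $s$. The matrix polynomial
\[
R(\zeta):=T(\bar\zeta)^*\,T(\zeta)-(\zeta-z)(\zeta-\bar z)\,T_E(\zeta)
\]
has bounded degree and bounded coefficients. It vanishes to order $p$ at $s$, because $K^*K=|x-z|^2E$. With $X:=T(z)$ and $Y:=T(\bar z)$ we obtain
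\[
\|Y^*X\|=\|R(z)\|\leq C|t|^p.
\]

(ii) Let $\Pi$ be the spectral projection of $XX^*$ for the eigenvalues greater than $|t|^p$. Then $\|(1-\Pi)X\|\leq|t|^{p/2}$. Moreover, $\Pi=XW$ with $W:=X^*(XX^*)^{-1}\Pi$, the inverse being taken on the range of $\Pi$, and $\|W\|\leq|t|^{-p/2}$. Hence $\|\Pi Y\|=\|Y^*XW\|\leq C|t|^{p/2}$. Since $p/2=k+1$, we have shown that
\begin{equation}\label{small}
\|(1-\Pi)X\|+\|\Pi Y\|\leq C|t|^{k+1}.
\end{equation}

(iii) We now define the smooth function
\[
L(x):=\frac{(1-\Pi)K(x)}{x-z}+\frac{\Pi K(x)}{x-\bar z}.
\]
The two summands have orthogonal ranges and $|x-z|=|x-\bar z|$, so $L^*L=K^*K/|x-z|^2=E$. The first summand equals
\[
(1-\Pi)\frac{T(x)-T(z)}{x-z}+\frac{(1-\Pi)X}{x-z}+(1-\Pi)\frac{K(x)-T(x)}{x-z}.
\]
Here the first term is a polynomial with bounded coefficients. The $j$-th derivative of the second term is at most $Cj!\,|t|^{k-j}$ by \eqref{small}, which is bounded for $j\leq k$. The third term is bounded in $C^k$ by Lemma \ref{remainder}. The second summand is treated in the same way, with $\Pi$, $\bar z$ and $Y$ in place of $1-\Pi$, $z$ and $X$.
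\end{proof}

\section{Factors of Nearly Polynomial Functions}\label{sec:local}

We now combine the two previous sections with the induction hypothesis. To apply Proposition \ref{descent} we need quadratic divisors of the diagonal entry $a$. Since $a$ is not analytic, we locate its complex zeros with the help of Taylor polynomials.

\begin{lemma}\label{peel}
Let $a$ be a nonzero real polynomial which is nonnegative on $[-3,3]$ and vanishes at $s\in(-3,3)$, and let $p>\deg a$. Let $a_n\geq0$ be smooth functions on $[-3,3]$ which are bounded in $C^p$ and converge uniformly to $a$. Then for all large $n$ we have
\[
a_n=|x-z_n|^2w_n,
\]
where $z_n\in\C$ tends to $s$, and the $w_n\geq0$ are smooth, bounded in $C^{p-2}$ and converge uniformly to the polynomial $a/(x-s)^2$.
\end{lemma}

\begin{proof}
Note that $s$ is a multiple zero of $a$, so $p\geq3$.

(i) By the Arzel\`a--Ascoli Theorem, $a_n\to a$ in $C^{p-1}$. The continuous functions
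\[
\widetilde a_n(x+iy):=\sum_{j<p}\frac{a_n^{(j)}(x)}{j!}(iy)^j
\]
therefore converge to $a(x+iy)$, uniformly for $|x|\leq3$ and $|y|\leq1$. On each small circle around $s$ the polynomial $a$ has no zero and has positive winding number. The same holds for $\widetilde a_n$ if $n$ is large. Thus $\widetilde a_n$ has a zero $z_n$ for large $n$, and we can arrange that $z_n\to s$.

(ii) Let $T_n$ be the Taylor polynomial of degree less than $p$ of $a_n$ at $s_n:=\operatorname{Re}z_n$. Then $T_n(z_n)=0$. If $z_n$ is not real, then also $T_n(\bar z_n)=0$. If $z_n$ is real, then it is an interior zero of $a_n\geq0$, and hence a multiple zero of $T_n$. In both cases $(x-z_n)(x-\bar z_n)$ divides $T_n$, and the quotients have bounded coefficients. By Lemma \ref{remainder}, the functions $(a_n-T_n)/|x-z_n|^2$ are smooth and bounded in $C^{p-2}$. The same is thus true of $w_n:=a_n/|x-z_n|^2$. Finally, the $w_n$ converge to $a/(x-s)^2$ at each $x\neq s$ and are bounded in $C^1$, so they converge uniformly.
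\end{proof}

\begin{proposition}\label{local}
\emph{(Local factors).} Let $N\geq1$ and assume $(\mathrm{F}_{N-1})$. For all $\nu,k\geq1$ there are $m>\nu$ and $\varepsilon,C>0$ with the following property. Let $J$ be a compact interval and let $F\in C^\infty(3J,\M_N(\C))$ satisfy $F\geq0$, $\sigma:=\sup_{3J}\|F\|>0$ and
\begin{equation}\label{nearly}
|J|^j\sup_{3J}\|F^{(j)}\|\leq\varepsilon\sigma\qquad\text{for }\nu<j\leq m.
\end{equation}
Then $F$ has a factor $H$ on $2J$ with $|H|_{k,2J}\leq C\sqrt\sigma$.
\end{proposition}

\begin{proof}
We may assume that $J=[-1,1]$ and $\sigma=1$. Define $k_0:=k$ and $k_{i+1}:=2k_i+2$. Let $m'\geq k_\nu$ be the integer that $(\mathrm{F}_{N-1})$ assigns to $k_\nu$, and put $m:=m'+\nu+3$. Suppose that no $\varepsilon$ and $C$ work for this $m$. Then there are functions $F_n$ satisfying the hypotheses with $\varepsilon=1/n$ such that $F_n$ has no factor $H$ on $[-2,2]$ with $|H|_{k,[-2,2]}\leq n$. We derive a contradiction in three steps.

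(i) By Lemma \ref{interpolation} the $F_n$ are bounded in $C^m$. After passing to a subsequence, they converge in $C^{m-1}$ to a matrix polynomial $P$ of degree at most $\nu$ with $\sup_{[-3,3]}\|P\|=1$ and $P\geq0$ on $[-3,3]$. Conjugating by a constant unitary matrix, we may assume that $P_{11}\neq0$. Put $a_n:=(F_n)_{11}$.

The zeros of $P_{11}$ in $[-2,2]$ have even multiplicities, with a sum $2\mu\leq\nu$. Applying Lemma \ref{peel} $\mu$ times, we get for large $n$
\[
a_n=w_n\prod_{i=1}^\mu|x-z_{n,i}|^2.
\]
Here each sequence $(z_{n,i})_n$ converges to a point of $[-2,2]$. The $w_n$ are smooth, are bounded in $C^{m-\nu}$, and converge uniformly to a polynomial which is strictly positive on $[-2,2]$.

(ii) Let $S_n\geq0$ be associated with $F_n$ as in Lemma \ref{split}. Fix a real cut-off function $\chi$ supported in $(-3,3)$ which equals $1$ on $I:=[-\frac52,\frac52]$. By $(\mathrm{F}_{N-1})$, the functions $\chi^2S_n$ have factors that are bounded in $C^{k_\nu}$. Lemma \ref{split} (a) then yields factors $K_n$ on $I$, bounded in $C^{k_\nu}$, with
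\[
K_n^*K_n=a_nF_n=\Bigl(\prod_{i=1}^\mu|x-z_{n,i}|^2\Bigr)w_nF_n.
\]
For $N=1$ we simply take $K_n=a_n$.

(iii) The product of $w_nF_n$ with any selection of the quadratic divisors is bounded in $C^{k_\nu}$. For large $n$ we can therefore apply Proposition \ref{descent} $\mu$ times, passing from $C^{k_\mu}$-bounds to $C^{k_{\mu-1}}$-bounds and so on. This gives factors $L_n$ of $w_nF_n$ on $I$ which are bounded in $C^k$. Now $L_n/\sqrt{w_n}$ is a factor of $F_n$ on $[-2,2]$, and these factors are bounded in $C^k$. This contradicts the choice of the $F_n$.
\end{proof}

\section{The Factorization Theorem on the Line}\label{sec:global}

The constants in Proposition \ref{local} may grow very quickly with $\nu$ and $k$, but they do not depend on the interval. We can thus afford large values of $\nu$ and $k$ on intervals that are short enough. This section turns the observation into a construction.

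\begin{theorem}\label{main}
\emph{(Factorization with estimates).} The assertion $(\mathrm{F}_N)$ holds for every $N$.
\end{theorem}

\begin{proof}
Assume $(\mathrm{F}_{N-1})$ and fix $k\geq1$. The proof has five steps.

(i) We first fix the constants. For $q\geq k$ let $m_q$, $\varepsilon_q$ and $C_q$ be given by Proposition \ref{local}, applied with $\nu=2q+4$ and with $q$ in place of $k$. We may assume that $\varepsilon_q\leq e^{-4}$. Put $B_q:=2^{q+1}C_q$, and choose a nondecreasing sequence $\Gamma_q\geq1$ with
\[
\Gamma_q\geq(2^q+1)\,c_q\,\gamma(N,q),
\]
where $c_q$ comes from Lemma \ref{interpolation} and $\gamma(N,q)$ from Proposition \ref{glue}. None of these numbers depends on $F$. By homogeneity it suffices to consider a compactly supported $F\geq0$ with $\|F\|_{m_k,\R}\leq\varepsilon_k$, and to find a factor $H$ with
\[
\|H\|_{k,\R}\leq\Theta:=\max(1,\Gamma_kB_k).
\]

Choose integers $0=n_k<n_{k+1}<\cdots$, depending on $F$, such that
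\begin{equation}\label{slow}
2^{-n_q}\|F\|_{m_q,\R}\leq\varepsilon_q\quad(q\geq k),\qquad 2^{-n_q}\Gamma_qB_q\leq1/q\quad(q>k).
\end{equation}
A \emph{dyadic interval} is an interval $J=[i2^{-n},(i+1)2^{-n}]$ with $i\in\mathbb{Z}$ and $n\geq0$. If $n_q\leq n<n_{q+1}$, we put
\[
q(J):=q,\qquad\theta(J):=\Gamma_qB_q|J|,\qquad\sigma(J):=\sup_{3J}\|F\|.
\]
Then $\theta(J)\leq\Theta$. Moreover, $q(J)\to\infty$ and $\theta(J)\to0$ as $|J|\to0$.

(ii) Next, we construct a tiling. Let $\Phi$ be the closed set of points at which $F$ is flat, and $\Omega:=\R\setminus\Phi$. Call a dyadic interval $J$ \emph{large} if
\[
\sigma(J)\geq|J|^{2q(J)+4},
\]
and call the maximal large intervals \emph{tiles}. Distinct tiles have disjoint interiors. No interval of length $1$ is large, because $\sup\|F\|<1$.

Let $J$ be large, $q:=q(J)$ and $\nu:=2q+4$. For $\nu<j\leq m_q$ we get from \eqref{slow}
\begin{equation}\label{hyp}
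|J|^j\sup_{3J}\|F^{(j)}\|\leq|J|^{\nu+1}\|F\|_{m_q,\R}\leq\varepsilon_q|J|^\nu\leq\varepsilon_q\sigma(J).
\end{equation}
If $3J$ contained a point of $\Phi$, then Taylor's formula at this point would give
\[
\sigma(J)\leq\frac{3^{\nu+1}}{(\nu+1)!}\,\varepsilon_q\sigma(J)\leq e^{-1}\sigma(J),
\]
which is impossible. Hence $3J\subseteq\Omega$.

Conversely, let $x\in\Omega$. There are $p\geq0$ and $c>0$ with $\sup_{|y-x|\leq r}\|F(y)\|\geq cr^p$ for small $r$. Since $q(J)\to\infty$, all sufficiently short dyadic intervals containing $x$ are large. Thus $x$ has a neighbourhood which is covered by at most two tiles. It follows that the tiles form a locally finite covering of $\Omega$, and that each endpoint of a tile is an endpoint of exactly one other tile.

(iii) We now factor $F$ near each tile. Let $J$ be a tile and $q:=q(J)$. Its dyadic parent $J^+$ is not large, has length $2|J|\leq1$, and satisfies $q(J^+)\geq q-1$ and $3J\subseteq3J^+$. Therefore
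\[
\sigma(J)\leq\sigma(J^+)\leq(2|J|)^{2q+2}.
\]
By \eqref{hyp}, Proposition \ref{local} applies. It gives a factor $H_J$ of $F$ on $2J$ with $|H_J|_{q,2J}\leq C_q(2|J|)^{q+1}$, and hence
\begin{equation}\label{tile}
\sup_{2J}\|H_J^{(j)}\|\leq B_q|J|^{q+1-j}\leq\theta(J)\qquad(0\leq j\leq q).
\end{equation}

(iv) The local factors are glued as follows. Let $e$ be the common endpoint of two tiles $J$ and $J'$ with $|J'|\leq|J|$, so that $q:=q(J)\leq q':=q(J')$. Put
\[
Z_e:=\bigl[e-\tfrac14|J'|,\,e+\tfrac14|J'|\bigr]\subseteq2J\cap2J'.
\]
The intervals $Z_e$ are pairwise disjoint, because each of them covers at most a quarter of either adjacent tile.

Let $\beta:=\max(B_q|J|,B_{q'}|J'|)$. By \eqref{tile}, the $q$-th derivatives of $H_J$ and $H_{J'}$ are at most $\beta$ on $Z_e$. Both functions are factors of $F$, so on $Z_e$ we also have
\[
\|H_J\|=\|H_{J'}\|\leq B_{q'}|J'|^{q'+1}\leq2^q\beta|Z_e|^q.
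\]
By Lemma \ref{interpolation}, both have $|\cdot|_{q,Z_e}$-norm at most $(2^q+1)c_q\beta|Z_e|^q$. Proposition \ref{glue} gives a factor $H_e$ on $Z_e$ which agrees near each endpoint of $Z_e$ with the factor of the tile containing that endpoint, and which satisfies $|H_e|_{q,Z_e}\leq\Gamma_q\beta|Z_e|^q$. Since $|Z_e|\leq1$ and $\Gamma_q\leq\Gamma_{q'}$, we obtain
\begin{equation}\label{zone}
\|H_e\|_{q,Z_e}\leq\max\bigl(\theta(J),\theta(J')\bigr).
\end{equation}
Define $H:=H_e$ on each $Z_e$, and $H:=H_J$ on the rest of each tile $J$. Then $H$ is smooth on $\Omega$, and $H^*H=F$ there. By \eqref{tile} and \eqref{zone}, its derivatives of order at most $k$ are bounded by $\Theta$.

(v) It remains to extend $H$ across $\Phi$. The definition of $H$ at a point $x\in\Omega$ involves one or two tiles $J$. Each of them satisfies $x\in2J$ and $3J\subseteq\Omega$, whence $|J|\leq2\dist(x,\Phi)$. As $\dist(x,\Phi)\to0$, we thus have $q(J)\to\infty$ and $\theta(J)\to0$ for these tiles. Now \eqref{tile} and \eqref{zone} show that $H^{(j)}(x)\to0$ for every fixed $j\geq0$. By Lemma \ref{extension}, the extension of $H$ by zero is smooth on $\R$ and flat on $\Phi$. Since $F$ vanishes on $\Phi$, this extension is a factor of $F$, and $\|H\|_{k,\R}\leq\Theta$.
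\end{proof}

\begin{corollary}\label{finite}
For all $N,k\geq1$ there is an $m$ such that every compactly supported positive semidefinite $F\in C^m(\R,\M_N(\C))$ equals $H^*H$ for some $H\in C^k(\R,\M_N(\C))$.
\end{corollary}

\begin{proof}
Let $m$ belong to $k+1$ in $(\mathrm{F}_N)$. Convolution with a nonnegative mollifier preserves positivity and does not increase the $C^m$-norm. The mollified functions therefore have factors that are bounded in $C^{k+1}$, and a subsequence of these converges locally in $C^k$.
\end{proof}

\section{Sections of Algebra Bundles and Functions of Several Variables}\label{sec:bundles}

In this section we prove Theorem B and give an application in higher dimensions. A \emph{bundle of finite-dimensional C*-algebras} is a locally trivial smooth bundle $\mathbb{A}\to M$ whose fibre is a finite direct sum of matrix algebras and whose transition functions take values in the $*$-automorphisms. We write $\Gamma\mathbb{A}$ for its algebra of smooth sections, and call a section \emph{positive} if all its values are positive.

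\begin{theorem}\label{bundle}
If $\dim M\leq1$, then every positive $F\in\Gamma\mathbb{A}$ equals $h^*h$ for some $h\in\Gamma\mathbb{A}$.
\end{theorem}

\begin{proof}
The case $\dim M=0$ is clear. Otherwise we may assume that $M$ is a line or a circle. Divide $M$ into a locally finite family of compact arcs with disjoint interiors, each contained in an open arc over which $\mathbb{A}$ is trivial. Given one of the compact arcs, multiply $F$ by the square of a cut-off function which equals $1$ near this arc and is supported in the open arc. Theorem \ref{main}, applied to each matrix block, gives a smooth solution of $h^*h=F$ near the compact arc.

Around the endpoints of the arcs choose pairwise disjoint small intervals on which both adjacent solutions are defined. On each of them we glue the two solutions, block by block in one trivialization, using Proposition \ref{glue}. The result is a global section.
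\end{proof}

\noindent
Theorem A is the case of the trivial bundle over $\R$ with fibre $\M_N(\C)$. For $N=1$ one takes the real and imaginary parts of the factor.

The second half of Theorem B rests on a known rescaling argument (cf.\ \cite{BBCP06}, \cite{KS21a}), which we include for completeness.

\begin{example}\label{plane}
(Failure in higher dimensions). Motzkin's polynomial $Q(x,y)=x^4y^2+x^2y^4-3x^2y^2+1$ is nonnegative, but not a sum of squares of polynomials \cite{Mo67}. Let $\chi\geq0$ be a smooth function supported in the unit disc of $\R^2$ which equals $1$ on the disc of radius $\frac12$. For $j\geq1$ put $v_j:=(2^{-j},0)$, $r_j:=2^{-j-2}$ and $\delta_j:=e^{-j^2}$, and define
\[
f(v):=\sum_{j\geq1}\delta_j^7\,\chi\Bigl(\frac{v-v_j}{r_j}\Bigr)\,Q\Bigl(\frac{v-v_j}{\delta_j}\Bigr).
\]
The summands have disjoint supports, and the $j$-th one has $C^k$-norm $O(\delta_jr_j^{-k})$. Hence $f$ is smooth, nonnegative and compactly supported.

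Suppose that $f=\sum_{i=1}^lh_i^2$ with real smooth $h_i$. For large $j$ the functions $g_{ij}(v):=\delta_j^{-7/2}h_i(v_j+\delta_jv)$ satisfy $\sum_ig_{ij}^2=Q$ on the unit disc, and their fourth derivatives are $O(\delta_j^{1/2})$ there. They therefore differ from their cubic Taylor polynomials by $o(1)$, and these polynomials are bounded. Passing to a convergent subsequence exhibits $Q$ as a sum of squares of polynomials, which is a contradiction.

Now let $n=\dim M\geq2$. Choose a chart $\R^2\times\R^{n-2}$ over which $\mathbb{A}$ is trivial, and a compactly supported smooth $\psi\geq0$ on $\R^{n-2}$ with $\psi(0)=1$. The section $f(v)\psi(u)\cdot1$, extended by zero, is positive. If it were a finite sum $\sum h_i^*h_i$, then we could represent the fibre unitally on some $\C^N$ and obtain $f(v)=\sum|h_i(v,0)e_1|^2$. We have just seen that this is impossible. This completes the proof of Theorem B.
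\end{example}

In several variables smooth sums of squares are known to exist under a Morse--Bott condition on the zeros (cf.\ \cite{MBR24}). Theorem A allows one completely degenerate direction:

\begin{corollary}
Let $f\geq0$ be a smooth function on a manifold of dimension $n\geq1$ whose Hessian has rank at least $n-1$ at every zero of $f$. Then $f$ is a sum of $(n+1)^2$ squares of smooth functions. The conclusion fails in general if $n-1$ is replaced by $n-2$.
\end{corollary}

\begin{proof}
Near a zero, the Morse Lemma with parameters gives coordinates $(x,u)\in\R\times\R^{n-1}$ in which $f=g(x)+|u|^2$, and necessarily $g\geq0$. By Theorem \ref{bundle}, $f$ is a sum of $n+1$ squares there. Near any other point $f$ is a square. Every open covering of an $n$-manifold has a refinement consisting of $n+1$ families of pairwise disjoint open sets. Hence the manifold is covered by open sets $V_0,\ldots,V_n$ on each of which $f$ is a sum of $n+1$ squares. Choose smooth functions $\chi_i$ supported in $V_i$ with $\sum\chi_i^2=1$, and write $f=\sum\chi_i^2f$.

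For the last assertion take $f(v)+|u|^2$ on $\R^2\times\R^{n-2}$, with $f$ as in Example \ref{plane}, and restrict to $u=0$.
\end{proof}

\section{Outlook: Infinite-Dimensional Fibres and Sharp Estimates}

The proof of Theorem \ref{main} is an induction on the size of the matrices, and every step uses up derivatives. It therefore gives no information in infinite dimensions, although positive operator polynomials in one variable do factor \cite{RR71}.

\begin{problem}
(Operator-valued factors). Let $\mathcal{H}$ be an infinite-dimensional Hilbert space. Is every positive element of $C^\infty(\R,B(\mathcal{H}))$ of the form $H^*H$ with $H\in C^\infty(\R,B(\mathcal{H}))$?
\end{problem}

For the same reason the integer $m$ that we obtain in Corollary \ref{finite} is very large. For $N=1$ Bony's theorem gives the much better value $m=2k$.

\begin{problem}
(Loss of derivatives). Does Corollary \ref{finite} hold with $m=2k$ for all $N$?
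\end{problem}

\appendix

\section{Three Facts from Calculus}

The following standard lemmas were used above. All functions take values in $\M_N(\C)$.

\begin{lemma}\label{interpolation}
For each $k\geq1$ there is a constant $c_k$ such that every smooth function $g$ on a compact interval $I$ satisfies
\[
|g|_{k,I}\leq c_k\Bigl(\sup_I\|g\|+|I|^k\sup_I\|g^{(k)}\|\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume that $I=[0,1]$ and, by applying linear functionals, that $g$ is scalar. Let $T$ be the Taylor polynomial of degree less than $k$ at $0$. Then $\|g-T\|_{k,I}\leq\sup_I|g^{(k)}|$. Moreover, $\|T\|_{k,I}$ is bounded by a multiple of $\sup_I|T|$, because all norms on the polynomials of degree less than $k$ are equivalent.
\end{proof}

\begin{lemma}\label{remainder}
Let $I\subseteq[-3,3]$ be a compact interval, $g$ a smooth function on $I$, and $T$ its Taylor polynomial of degree less than $p$ at $s\in I$. If $d\leq p$ and $z_1,\ldots,z_d\in\C$ have real part $s$, then $(g-T)/\prod_i(x-z_i)$ is smooth on $I$. Its $C^{p-d}$-norm is at most $C\|g\|_{p,I}$, where $C$ depends only on $p$.
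\end{lemma}

\begin{proof}
Smoothness follows from Hadamard's Lemma, since $g-T$ vanishes to order $p$ at $s$. For $l\leq p$ we have $\|(g-T)^{(l)}(x)\|\leq|x-s|^{p-l}\|g\|_{p,I}$. Since $|x-z_i|\geq|x-s|$, the Leibniz rule bounds the $j$-th derivative of the quotient at $x\neq s$ by $C|x-s|^{p-d-j}\|g\|_{p,I}$ for $j\leq p-d$.
\end{proof}

\begin{lemma}\label{extension}
Let $\Phi\subseteq\R$ be closed and nonempty, and let $g$ be smooth on $\R\setminus\Phi$. Suppose that $g^{(j)}(x)\to0$ as $\dist(x,\Phi)\to0$, for each $j\geq0$. Then the extension of $g$ by zero is smooth on $\R$ and flat on $\Phi$.
\end{lemma}

\begin{proof}
Let $g_j$ be the extension of $g^{(j)}$ by zero, which is continuous. Let $y\in\Phi$ and $x\notin\Phi$, and let $y'$ be the point of $\Phi$ between $y$ and $x$ that is nearest to $x$. The Mean Value Inequality on the interval from $y'$ to $x$ gives
\[
\|g_j(x)\|\leq|x-y|\sup_{|\xi-y|\leq|x-y|}\|g_{j+1}(\xi)\|=o(|x-y|).
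\]
Hence $g_j'(y)=0$, and so $g_j'=g_{j+1}$ on all of $\R$.
\end{proof}

\begin{thebibliography}{BBCP06}

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, Berlin, 1998.

\bibitem[Bo05]{Bo05} J.-M.~Bony, Sommes de carr\'es de fonctions d\'erivables, \emph{Bull. Soc. Math. France} 133 (2005), 619--639.

\bibitem[BBCP06]{BBCP06} J.-M.~Bony, F.~Broglia, F.~Colombini and L.~Pernazza, Nonnegative functions as squares or sums of squares, \emph{J. Funct. Anal.} 232 (2006), 137--147.

\bibitem[Br79]{Br79} G.~W.~Brumfiel, \emph{Partially Ordered Rings and Semi-Algebraic Geometry}, London Math. Soc. Lecture Note Ser. 37, Cambridge University Press, 1979.

\bibitem[Ca64]{Ca64} J.~W.~S.~Cassels, On the representation of rational functions as sums of squares, \emph{Acta Arith.} 9 (1964), 79--82.

\bibitem[FP78]{FP78} C.~Fefferman and D.~H.~Phong, On positivity of pseudo-differential operators, \emph{Proc. Nat. Acad. Sci. U.S.A.} 75 (1978), 4673--4674.

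\bibitem[Fr68]{Fr68} M.~I.~Freidlin, On the factorization of non-negative definite matrices, \emph{Theory Probab. Appl.} 13 (1968), 354--356.

\bibitem[Gl63]{Gl63} G.~Glaeser, Racine carr\'ee d'une fonction diff\'erentiable, \emph{Ann. Inst. Fourier} 13 (1963), 203--210.

\bibitem[Ja70]{Ja70} V.~A.~Jakubovi\v{c}, Factorization of symmetric matrix polynomials, \emph{Soviet Math. Dokl.} 11 (1970), 1261--1264.

\bibitem[KS21a]{KS21a} L.~Korobenko and E.~Sawyer, Sums of squares I: scalar functions, arXiv preprint, 2021.

\bibitem[KS21b]{KS21b} L.~Korobenko and E.~Sawyer, Sums of squares II: matrix functions, arXiv preprint, 2021.

\bibitem[MBR24]{MBR24} U.~Marteau-Ferey, F.~Bach and A.~Rudi, Second order conditions to decompose smooth functions as sums of squares, \emph{SIAM J. Optim.} 34 (2024), 616--641.

\bibitem[Mo67]{Mo67} T.~S.~Motzkin, The arithmetic-geometric inequality, in: \emph{Inequalities}, Academic Press, New York, 1967, 205--224.

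\bibitem[Ni71]{Ni71} L.~Nirenberg, A proof of the Malgrange preparation theorem, in: \emph{Proceedings of Liverpool Singularities Symposium I}, Lecture Notes in Math. 192, Springer, 1971, 97--105.

\bibitem[Pi07]{Pi07} F.~Pieroni, On the real algebra of Denjoy--Carleman classes, \emph{Selecta Math. (N.S.)} 13 (2007), 321--351.

\bibitem[RR71]{RR71} M.~Rosenblum and J.~Rovnyak, The factorization problem for nonnegative operator valued functions, \emph{Bull. Amer. Math. Soc.} 77 (1971), 287--318.

\bibitem[Wa13]{Wa13} S.~Wagner, A geometric approach to noncommutative principal torus bundles, \emph{Proc. London Math. Soc.} (3) 106 (2013), 1179--1222. Numbering follows the arXiv version.

\end{thebibliography}

\end{document}
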